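# Subconvexity for GL(3)×GL(2) L-functions in the level aspect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a fixed Hecke–Maass cusp form for $\mathrm{SL}_3(\mathbb Z)$. We prove that $L(1/2,\pi\times f)\ll P^{3/4-\delta}$, with an absolute $\delta>0$, for newforms $f$ of arbitrary level $P$, arbitrary nebentypus and bounded archimedean parameter. This includes the case of prime level. The main new input is a mean square estimate for Kloosterman fractions with factorable moduli.

## 1. Introduction

Let $\pi$ be a Hecke–Maass cusp form for $\mathrm{SL}_3(\mathbb Z)$ with coefficients $A(r,n)$. Let $f$ be a holomorphic or Maass cuspidal newform of level $P$, nebentypus $\chi \bmod P$ and Hecke eigenvalues $\lambda(n)$. The $L$-function
$$L(s,\pi\times f)=\sum_{r,n\ge1}\frac{A(r,n)\lambda(n)\chi(r)}{(r^2n)^s}$$
has conductor $P^3$, so the convexity bound is $P^{3/4+\varepsilon}$.

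**Theorem 1.** *There is an absolute constant $\delta>0$ such that, for every integer $P\ge1$, every such $f$ and every real $t_0$,*
$$L(\tfrac12+it_0,\pi\times f)\ll P^{3/4-\delta}.$$
*The implied constant depends only on $\pi$, $t_0$, and a bound for the weight or Laplace eigenvalue of $f$.*

We assume neither self-duality nor the Ramanujan conjecture. The exponent $\delta$ is effective but small, and we do not compute it.

### Previous results

Power savings were known in the following cases.

- Twists of a fixed form by a character: quadratic characters with $\pi$ self-dual (Blomer [Bl]), prime modulus (Sharma [Sh]), and prime power modulus (Kumar–Mallesham–Singh [KMaS]).
- Both forms varying, with $\pi$ of prime level $P_1$, $P$ a different prime, and $P^{1/2+\varepsilon}<P_1<P^{3/2-\varepsilon}$ (Kumar–Munshi–Singh [KMS]).
- Fixed $\pi$, trivial nebentypus and $P=p^j$ with $j\ge2$ (Munshi, 2026; see the account in [Mit, §1]).

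For fixed $\pi$ and prime $P$, Khan [Kh] proved a conditional result for self-dual $\pi$. To my knowledge, the only unconditional savings in this case were logarithmic [ST]. Theorem 1 settles the prime level case, together with all other levels.

### Method

We use the strategy of Aggarwal, Kumar, Kwan, Leung, Li and Young [AKKLLY] for GL(2)×GL(2). One amplifies by replacing $\lambda(n)$ with $\lambda(\ell n)$, separates the two forms by the circle method, and dualises both. One then eliminates $f$ by Cauchy–Schwarz in its own dual variable and applies Poisson summation. The nebentypus becomes an arbitrary coefficient, and the saving comes from Kloosterman fractions.

For GL(3)×GL(2) the dual sum is, as in [KMS], essentially
$$\sum_{q\asymp P^{3/4}}\ \sum_{m\asymp P}\ \sum_{n\asymp P^{3/4}}\chi(q)\overline{\lambda(m)}A(n,1)\,e\Big(\frac{Pn\overline m}{q}\Big),$$
and one must save more than $P^{1/2}$. Two new ingredients achieve this.

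1. Theorem 4 gives square-root cancellation on average when $q=cd$, with $c$ near $P^{1/4}$ and $d$ near $P^{1/2}$. Weil's bound alone just fails to prove it. The remaining saving comes from a bilinear estimate for matrix–vector products (Proposition 3).
2. Lemma 7 shows that the circle method can be restricted to such moduli, although no good sup-norm bound for $f$ is available. The amplifier makes this restriction compatible with the diagonal term in Theorem 4.

The flexible circle method is Jutila's [Ju], and its use with factorable moduli follows Munshi [Mu]. The amplifier comes from [DFI]. Section 5.4 uses a geometric form of an argument of Deshouillers–Iwaniec [DI]. The substitution of a dual function in Proposition 3 is a device from additive combinatorics; see [PP].

## 2. Notation and quoted results

We write $U\prec V$ for $U\ll_\varepsilon P^\varepsilon V$, and assume that $P$ is large. Exponents written $O(1)$ are absolute. A star on a sum restricts it to reduced residues. Fix a smooth $\omega\ge0$ supported in $[1,2]$ with $\int\omega=1$.

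**GL(3).** We have [Go, Ch. 6]
$$A(r,n)=\overline{A(n,r)}=\sum_{j\mid(r,n)}\mu(j)A(r/j,1)A(1,n/j).$$
Put $\mathfrak a(r)=\sum_{j\mid r}|A(j,1)|$. This relation, with Rankin–Selberg theory and the bounds of Kim–Sarnak [KS] and Miller [Mi], gives
$$\sum_{n\le x}|A(r,n)|^2\ll\mathfrak a(r)^2x,\qquad \mathfrak a(r)\ll r^{2/5},\qquad\sum_{r\le x}\mathfrak a(r)^2\ll x^{1+\varepsilon},\tag{2.1}$$
$$\sum_{n\le x}A(r,n)e(n\theta)\ll\mathfrak a(r)x^{3/4+\varepsilon}\quad\text{uniformly in }\theta.\tag{2.2}$$
For $(a,q)=1$ and $V\in C_c^\infty(0,\infty)$, the Voronoi formula [MS] reads
$$\sum_nA(r,n)e\Big(\frac{an}q\Big)V\Big(\frac nX\Big)=q\sum_\pm\sum_{g\mid qr}\sum_{n\ge1}\frac{A(n,g)}{gn}S\Big(r\bar a,\pm n;\frac{qr}g\Big)\Phi_V^\pm\Big(\frac{g^2nX}{q^3r}\Big).\tag{2.3}$$
Here $\Phi_V^\pm(y)=\frac1{2\pi i}\int_{(\sigma)}y^{-s}\gamma_\pm(s)\widetilde V(-s)\,ds$, with $\widetilde V$ the Mellin transform. The functions $\gamma_\pm$ are holomorphic for $\sigma=\operatorname{Re}s\ge-3/5$, by [KS], and satisfy $\gamma_\pm(s)\ll_\sigma(1+|s|)^{3\sigma+3/2}$ there.

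**GL(2).** See [HM, §2], [Iw] and [KS]. Let $k$ be the weight. Normalise $f$ so that $|f|$ is $\Gamma_0(P)$-invariant and
$$f(x+iy)=\sum_{m\ne0}\frac{\lambda(|m|)}{\sqrt{|m|}}W(my)e(mx).$$
Then $y^jW^{(j)}(y)\ll_j|y|^{1/3}e^{-|y|}$, and $W(y)\ne0$ for $y\ge\eta_0$, where $\eta_0\asymp1$. Moreover
$$\lambda(n)\ll n^{7/64+\varepsilon},\qquad\sum_{n\le x}|\lambda(n)|^2\ll x(xP)^\varepsilon,\qquad\int_{\Gamma_0(P)\backslash\mathbb H}|f|^2\,\frac{dx\,dy}{y^2}\prec P.\tag{2.4}$$
The Fricke transform $\tilde f$ has an expansion of the same kind, with coefficients $\overline{\lambda(|m|)}$. For $(aP,q)=1$ and $z\in\mathbb H$, modularity gives
$$f\Big(\frac aq+z\Big)=\chi(q)\Big(\frac z{|z|}\Big)^{-k}\tilde f\Big(-\frac{\overline{aP}}q-\frac1{Pq^2z}\Big).\tag{2.5}$$

**Large sieves.** We use the classical additive large sieve and Weil's bound for Kloosterman sums [IK]. We also use Young's large sieve for rationals [Yo, Theorem 1.3]:
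$$\sum_{q\le Q}\ \sum_{\substack{\psi\bmod q\\ \text{primitive}}}\Big|\sum_{\substack{a,b\ge1,\ ab\le n\\(a,b)=1}}\alpha_{a,b}\psi(a)\overline{\psi(b)}\Big|^2\ll(Q^2+n)^{1+\varepsilon}\sum|\alpha_{a,b}|^2.\tag{2.6}$$

**Lattices.** For $v,w\in\mathbb C$ put $[v,w]=\operatorname{Im}(\bar vw)$. Let $\operatorname{sv}(\Lambda)$ be the length of a shortest nonzero vector of a lattice $\Lambda\subset\mathbb C$. A unimodular lattice has $O(1+Z^2)$ primitive vectors of length at most $Z$.

**Separation of variables.** Let $\Psi$ be supported in the ball of radius $K\ge2$ in $\mathbb R^n$, $n\le6$, with $\|\Psi\|_{C^7}\le K$. Then $\widehat\Psi(\xi)\ll K^{O(1)}(1+|\xi|)^{-7}$. Fourier inversion therefore separates its variables at a cost of $K^{O(1)}$.

Fix also a Schwartz function $\mathsf k$ with $\widehat{\mathsf k}=1$ on $[-1,1]$. A trigonometric polynomial $G$ of degree at most $X_1$ satisfies
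$$G(x+\theta)=\int_{\mathbb R}G(x+\sigma/X_1)\,\mathsf k(X_1\theta-\sigma)\,d\sigma.\tag{2.7}$$

## 3. Two properties of GL(3) exponential sums

Let $X,K\ge2$. We say that $G$ has **type $(X,K)$** if $G$ or $\overline G$ equals
$$X^{-1/2}\sum_nA(r,n)V(n/X)e(\ell nx),$$
where $1\le r,|\ell|\le K$, and $V$ is smooth, supported in $[1/K,K]$, with $\|V\|_{C^{20}}\le K$.

Such a $G$ has degree at most $K^2X$, and $\|G\|_2\ll K^{O(1)}$. The function $X^{-1}G'$ has type $(X,K^{O(1)})$, and $G(\cdot+\sigma/X)$ has type $(X,(K(1+|\sigma|))^{O(1)})$. Changing $X$ by a factor $K^{O(1)}$ only replaces $K$ by $K^{O(1)}$.

For $\mu>0$ define
$$\mathcal N_{\mu,X}(x)=\#\{(q,b)\in\mathbb Z^2:\ 1\le q\le\mu\sqrt X,\ |qx-b|\le\mu/\sqrt X\}.$$

**Lemma 2.** *Let $G$ have type $(X,K)$.*

(i) *For every $\mu>0$, $\ \int_0^1|G|^2\mathcal N_{\mu,X}\,dx\ll K^{O(1)}\mu^2$.*

(ii) *For $q\le K\sqrt X$ and $j\in\mathbb Z$, $\ \sum^*_{a\bmod q}G(a/q)e(j\bar a/q)\ll K^{O(1)}X^{2/5+\varepsilon}$.*

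*Proof.* (i) The number $\mathcal N_{\mu,X}(x)$ is at most each of
$$\mathcal N_{|\ell|\mu,X}(\ell x),\qquad \mathcal N_{(1+|\tau|)\mu,X}(x+\tau/X),\qquad \mathcal N_{K\mu,X'}(x)\quad(K^{-2}\le X'/X\le K^2).\tag{3.1}$$
By the Hecke relation and a partition of unity, we may therefore assume that $r=\ell=1$ and that $V$ is supported in $[1,1+\varepsilon_0]$. Here $\varepsilon_0>0$ is small in terms of $\pi$, and $X>0$ is now arbitrary.

Let $\phi$ be the Maass form and $\mathcal W$ its Whittaker function. Use the Iwasawa coordinates $x_1,x_3,y_1$ and $z=x_2+iy_2$. If $\gamma\in\mathrm{SL}_2(\mathbb Z)$ has bottom row $(c,d)$, the coefficient of $e(cx_3+dx_1)$ in $\phi$ is [Go, Ch. 6]
$$\sum_{n\ne0}\frac{A(1,n)}{|n|}\mathcal W\big(y_1|cz+d|,|n|\operatorname{Im}\gamma z\big)e(n\operatorname{Re}\gamma z).$$
Fix $u_0,v_0$ with $\mathcal W(u_0,v_0)\ne0$, and put
$$H(x+iy)=\sum_{n\ne0}\frac{A(1,n)}{|n|}\mathcal W\big(u_0(Xy/v_0)^{-1/2},|n|y\big)e(nx).$$
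Since $\phi$ is bounded, Bessel's inequality with $y_1=u_0(X\operatorname{Im}z/v_0)^{-1/2}$ gives $\sum_{\gamma\in\Gamma_\infty\backslash\mathrm{SL}_2(\mathbb Z)}|H(\gamma z)|^2\ll1$ for all $z$.

Multiply this by the invariant function $\#\{(q,b)\ne0:|qz-b|^2\le C\mu^2\operatorname{Im}z\}$. Its integral over $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$ is $O(\mu^2)$. For a suitable constant $C$, it majorises $\mathcal N_{\mu,X}(x)$ when $1\le Xy/v_0\le1+\varepsilon_0$. Unfolding gives
$$X\int_0^1|H(x+iy)|^2\mathcal N_{\mu,X}(x)\,dx\ll\mu^2$$
on average over these $y$, for every $\mu$.

For each such $y$ we have $G(x)=X^{1/2}\int\widehat U_y(\tau)H(x+\tau/X+iy)\,d\tau$, where
$$U_y(t)=tV(t)\big/\mathcal W\big(u_0(Xy/v_0)^{-1/2},tXy\big).$$
Cauchy–Schwarz and the second bound in (3.1) prove (i).

(ii) Write $\ell/q=\ell'/q'$ in lowest terms, apply (2.3), and open the Kloosterman sums. This gives
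$$G(a/q)=\sum_{t\bmod q'r}\mathsf g(t)\,e(\overline{\ell'a}\,t/q'),$$
with $\mathsf g(t)$ independent of $a$. Explicitly, with $g=(t,q'r)$ and a real $\theta_t$,
$$\mathsf g(t)=\frac{q'}{g\sqrt X}\sum_\pm\sum_n\frac{A(n,g)}ne(\pm n\theta_t)\Phi_V^\pm\Big(\frac{g^2nX}{q'^3r}\Big).$$
By (2.2), the series $\sum_nA(n,g)e(n\theta)n^{-1-s}$ converges and is $O((1+|s|)\mathfrak a(g))$ for $\operatorname{Re}s\ge-1/5$. Moving the contour to that line gives
$$\mathsf g(t)\ll K^{O(1)}\mathfrak a(g)g^{-3/5}q^{2/5}X^{-3/10}\ll K^{O(1)}X^{-1/10}.$$
The sum over $a$ now produces Ramanujan sums $c_q$, and $\sum_{t\bmod q}|c_q(t)|\ll q^{1+\varepsilon}$. This proves (ii). ∎

## 4. A bilinear estimate for matrix–vector products

Let $T\ge2$. Let $\mathcal M(H)$ be the set of integer $2\times2$ matrices whose entries are at most $HT$ in absolute value and whose determinant is a prime in $[T^2,2T^2]$.

**Proposition 3.** *There is an absolute $\delta_1>0$ with the following property. Let $K\ge2$, and let $\mathcal G\subset\mathcal M(K)$ consist of matrices in distinct cosets $\mathrm{SL}_2(\mathbb Z)g$. Let $F:\mathbb Z^2\to\mathbb C$ be supported on primitive $v$ with $T^3/K\le|v|\le KT^3$, and suppose that*
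$$\|F\|_2\le KT^3,\qquad\|\widehat F\|_\infty\le KT^{11/2}.$$
*Then the matrix $(F(gw))_{g\in\mathcal G,\,w\in\mathbb Z^2}$ has operator norm $\ll K^{O(1)}T^{4-\delta_1}$.*

*Proof.* Two matrices in $\mathcal M(H)$ with the same column lattice differ by an element of $\mathrm{SL}_2(\mathbb Z)$ with entries $O(H^2)$. A primitive vector $v$ lies in exactly one sublattice of each prime index. Hence
$$\#\{g\in\mathcal M(H):\det g=c,\ v\in g\mathbb Z^2\}\ll H^{O(1)}.\tag{4.1}$$
In particular, our matrix has Hilbert–Schmidt norm $\ll K^{O(1)}T^4$. We may therefore assume that $T$ is large and $K\le T^{1/1000}$.

**Step 1: large matrices and short vectors.** Let $1\le H\le T^{1/10}$. Let $\kappa$ run over all integer matrices with entries at most $B=HT^2$ in absolute value. Let $u$ run over primitive vectors with $T/H\le|u|\le HT$. We claim that
$$\|(F(\kappa u))_{\kappa,u}\|_{\rm op}\ll(HK)^{O(1)}T^{5-1/10}.\tag{4.2}$$

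Majorise the range of $\kappa$ by $\Omega(\kappa/B)$, where $\Omega\ge0$ is a Schwartz function with $\widehat\Omega$ supported in $[-1,1]^4$. It suffices to bound the Gram matrix
$$\Gamma(u,u')=\sum_\kappa\Omega(\kappa/B)F(\kappa u)\overline{F(\kappa u')}.$$
Fourier inversion and Poisson summation give
$$\Gamma(u,u')\ll B^4\iint\big(|\widehat F(\theta)|^2+|\widehat F(\theta')|^2\big)\,d\theta\,d\theta'.$$
The integral is over $\theta,\theta'\in(\mathbb R/\mathbb Z)^2$ with $\|\theta_iu_j-\theta_i'u_j'\|\le1/B$ for all $i,j$. These conditions imply $\|q\theta_i\|\le2/T$, where $q=\det(u,u')$.

For fixed $\theta$ they also confine each $\theta_i'$ to an interval of length $O(T^{-3})$. Indeed, the difference $\beta$ of two solutions satisfies $\beta u'=n+O(1/B)$ with $n\in\mathbb Z^2$. Then $|\det(u',n)|<1$, so $n\in\mathbb Zu'$ and $\|\beta\|\ll1/(B|u'|)$. The same statements hold with $\theta$ and $\theta'$ interchanged.

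For fixed $u$, each value of $q$ arises from $O(H^2)$ vectors $u'$. Schur's test gives
$$\|\Gamma\|_{\rm op}\ll H^6T^2\int|\widehat F(\theta)|^2n(\theta)\,d\theta,\qquad n(\theta)=\#\{|q|\le H^2T^2:\|q\theta_1\|,\|q\theta_2\|\le2/T\}.$$
The set where $n(\theta)\le T^{9/5}$ contributes at most $K^2T^{39/5}$ to the integral.

Suppose that $n(\theta)>T^{9/5}$. For each $i$, the symmetric convex body $|q|\le H^2T^2$, $|q\theta_i-b|\le2/T$ has area $8H^2T$ and contains more than $T^{9/5}$ integer points. These points must all be multiples of one vector. Hence $\|q_0\theta_i\|\ll T^{-14/5}$ for some $1\le q_0\ll H^2T^{1/5}$.

Such $\theta$ form a set of measure $O(H^4T^{-26/5})$. They contribute $\ll H^2T^2\cdot H^4T^{-26/5}\cdot K^2T^{11}=H^6K^2T^{39/5}$. This proves (4.2).

**Step 2: reduction to Step 1.** Let $\|\varphi\|_2=1$ and put $\eta(w)=\sum_{g\in\mathcal G}\varphi(g)F(gw)$. Then $\eta$ is supported on primitive vectors, and $\|\eta\|_2\ll K^{O(1)}T^4$. By Cauchy–Schwarz,
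$$\|\eta\|_2^4\le K^2T^6\sum_{gw=g'w'\ \text{primitive}}\varphi(g)\overline{\varphi(g')}\,\overline{\eta(w)}\,\eta(w').\tag{4.3}$$

Write $c=\det g$ and $c'=\det g'$. If $c\ne c'$, the lattice $\{w:gw\in g'\mathbb Z^2\}$ has index $c'$. Let $h$ be the matrix of a reduced oriented basis of it. Fix $1\le H\le T^{1/1000}$. Call $(g,g')$ *good* if $c\ne c'$ and $h\in\mathcal M(H)$, and *bad* otherwise.

*Bad pairs.* Fix $g,w$ with $gw$ primitive and $\eta(w)\ne0$. If $h\notin\mathcal M(H)$, then $h\mathbb Z^2$ contains $w$ and a nonzero $z$ with $|z|\ll T/H$. Thus $c'\mid\det(z,w)$. This determinant is nonzero, because $w$ is primitive and longer than $z$. So there are $O(T^2/H^2)$ possibilities for $c'$, including $c'=c$.

By (4.1) and Cauchy–Schwarz, bad pairs contribute to the sum in (4.3) at most
$$K^{O(1)}T^2H^{-1}\|\eta\|_2^2\ll K^{O(1)}T^{10}/H.$$

*Good pairs.* Put $h'=g'^{-1}gh$. This is an integer matrix of determinant $c$, and it lies in $\mathcal M(H')$ with $H'=4K^2H$. The solutions of $gw=g'w'$ are $w=hu$, $w'=h'u$ with $u\in\mathbb Z^2$. If $w$ and $w'$ are primitive then so is $gw$, since its content divides both $c$ and $c'$.

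The map $(g,g')\mapsto(h,h')$ is injective. Indeed, the row lattice of $g$ is contained in $\{x\in\mathbb Z^2:xh\in\mathbb Z^2h'\}$, and both have index $c$. So $(h,h')$ determines $g\in\mathcal G$, and then $g'$.

Let $\mathbf N=(\eta(hu))_{h\in\mathcal M(H'),\,u\in\mathbb Z^2}$. By Cauchy–Schwarz, good pairs contribute at most
$$\|\mathbf N\mathbf N^*\|_{\rm HS}\le\|\mathbf N\|_{\rm op}\|\mathbf N\|_{\rm HS}.$$
By (4.1), $\|\mathbf N\|_{\rm HS}\ll(HK)^{O(1)}T^5$.

To bound the operator norm, let $\|\varphi'\|_2=1$ and substitute the definition of $\eta$:
$$\sum_h\varphi'(h)\eta(hu)=\sum_\kappa\Big(\sum_{gh=\kappa}\varphi(g)\varphi'(h)\Big)F(\kappa u).$$
Only $\kappa$ with coprime entries contribute. For these, $\mathbb Z^2/\kappa\mathbb Z^2$ is cyclic. So there are at most two choices for $g\mathbb Z^2$, and $\ll K^{O(1)}$ factorisations $\kappa=gh$. The inner sum therefore has $\ell^2$-norm $\ll K^{O(1)}$ over these $\kappa$.

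The support of $F$ places $u$ in the range of Step 1, with $H$ replaced by $O(K^4H)$. Hence $\|\mathbf N\|_{\rm op}\ll(HK)^{O(1)}T^{5-1/10}$.

Altogether,
$$\|\eta\|_2^4\ll K^{O(1)}T^{16}\big(H^{-1}+H^{O(1)}T^{-1/10}\big).$$
Take $H$ to be a small power of $T$. ∎

## 5. Kloosterman fractions with factorable moduli

**Theorem 4.** *There is an absolute $\delta_2>0$ with the following property. Let $K\ge2$, and suppose that $R/P^{1/4}$, $D/P^{1/2}$ and $M/P$ lie in $[1/K,K]$. Let $G$ have type $(P^{3/4},K)$. Let $\mathcal C$ be a set of primes in $[R,2R]$ not dividing $P$, and let $\mathcal L$ be a set of $J$ pairwise coprime integers in $[1,K]$. If $|\beta_c|,|b_\ell|\le1$, then*
$$\sum_{\substack{D\le d\le4D\\(d,P)=1}}\ \sum_{|m|\le M}\Big|\sum_{\substack{c\in\mathcal C,\ \ell\in\mathcal L\\(\ell m,cd)=1}}\beta_cb_\ell\,G\Big(\frac{P\,\overline{\ell m}}{cd}\Big)\Big|^2\prec DMRJ\|G\|_2^2+K^{O(1)}P^{7/4-\delta_2}.$$

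In this section $U\lessapprox V$ means $U\prec K^{O(1)}V$. Theorem 4 and Lemma 5 below are trivial if $K$ exceeds a fixed small power of $P$, so in proving them we assume that it does not. Up to factors $K^{O(1)}$, we have $D=R^2$ and $M=P=R^4$.

### 5.1. Poisson summation

For a trigonometric polynomial $F$ and $1\le Q\le P$, we have
$$\sum_{q\le Q}\ \sideset{}{^*}\sum_{y\bmod q}\Big|\sum_{(\ell,q)=1}b_\ell F(y\bar\ell/q)\Big|^2\prec J(Q^2+K\deg F)\|F\|_2^2,\tag{5.1}$$
provided that $\widehat F(0)=0$ and $\deg F\le P$.

To see this, note that convolution operators on $(\mathbb Z/q)^\times$ are normal. So we may replace $b_\ell F(y\bar\ell/q)$ by $\overline{b_\ell}F(\ell y/q)$. Apply the large sieve to $\sum_{\ell\in\mathcal L}\overline{b_\ell}F(\ell x)$, whose squared norm is $\prec J\|F\|_2^2$. For each $q$, only $O(\log P)$ values of $\ell$ have $(\ell,q)>1$. They are removed by Cauchy–Schwarz and the large sieve for each $\ell$.

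Majorise the ranges of $d$ and $m$ by nonnegative smooth weights $\omega_1(d/D)$ and $\omega_2(m/M)$, with $\omega_1\in C_c^\infty(0,\infty)$ and $\widehat\omega_2\in C_c^\infty(\mathbb R)$. Open the square. By (5.1), the terms with $c_1=c_2$ contribute
$$\prec\frac M{RD}\,J(RD)^2\|G\|_2^2=DMRJ\|G\|_2^2.$$

For $c_1\ne c_2$, apply Poisson summation in $m$ modulo $q=dc_1c_2$. The zero frequency contributes
$$\ll\frac M{DR^2}\sum_{d\asymp D}\ \sideset{}{^*}\sum_{a\bmod d}\Big(\sum_c\Big|\sum_{(\ell,d)=1}b_\ell U_c(a\bar\ell)\Big|\Big)^2,$$
where, with $G_c(x)=\sum_n\widehat G(cn)e(nx)$,
$$U_c(a)=\sideset{}{^*}\sum_{\substack{y\bmod cd\\y\equiv a\ (d)}}G\Big(\frac y{cd}\Big)=c\,G_c\Big(\frac ad\Big)-1_{c\nmid d}\,G\Big(\frac{a\bar c}d\Big).$$
By Cauchy–Schwarz and (5.1), this contribution is
$$\prec\frac M{DR}JD^2\sum_c\big(R^2\|G_c\|_2^2+\|G\|_2^2\big)\prec DMRJ\|G\|_2^2.$$

The nonzero frequencies $h$ satisfy $|h|\ll K^{O(1)}$. Fix $h,\ell_1,\ell_2$. Put $s=\ell_1\ell_2$, $G_1(x)=G(\ell_2x)$ and $G_2(x)=G(\ell_1x)$. After the substitution $y\equiv P\,\overline{sm}\pmod q$, the corresponding term is
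$$\Sigma=\sum_{c_1\ne c_2}\beta_{c_1}\overline{\beta_{c_2}}\sum_{(d,Ps)=1}\Psi_{c_1c_2}\Big(\frac dD\Big)\sideset{}{^*}\sum_{y\bmod q}G_1\Big(\frac y{dc_1}\Big)\overline{G_2\Big(\frac y{dc_2}\Big)}\,e\Big(\frac{hP\,\overline{sy}}q\Big).$$
Here $\Psi_{c_1c_2}$ is supported in $\operatorname{supp}\omega_1$ and has $C^7$-norm $\lessapprox1$. It remains to prove that
$$\Sigma\lessapprox R^{7-\delta'}\quad\text{for some absolute }\delta'>0.\tag{5.2}$$

### 5.2. Fractions and lattices

Let $v$ be primitive in a lattice $\Lambda$. Complete it to a positively oriented basis $(v,v^+)$, and put
$$x(\Lambda,v)=\operatorname{Re}(v^+/v)\in\mathbb R/\mathbb Z.$$

Suppose that $v'$ is also primitive, with $[v',v]=q\operatorname{covol}\Lambda$ and $q\ge1$. Then $v'=yv-qv^+$ for a unit $y$ modulo $q$, and $v=\bar yv'+qv'^+$ for a suitable representative of $\bar y$. We call $(q,y)$ the *invariant* of $(v,v')$ in $\Lambda$. These two equations give, modulo 1,
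$$\frac yq=x(\Lambda,v)+\frac{\operatorname{Re}(v'/v)}q,\qquad\frac{\bar y}q=-x(\Lambda,v')+\frac{\operatorname{Re}(v/v')}q.\tag{5.3}$$

The superlattices of index $n$ in which $v$ stays primitive are $\mathbb Zv+\mathbb Z(v^++jv)/n$, for $j\bmod n$. This has the following consequence.

> **(★)** Let $(v,v')$ have invariant $(d,a)$ in $\Lambda$. The superlattices of index $n$ in which both vectors stay primitive correspond bijectively to the units $y\bmod dn$ with $y\equiv a\pmod d$. In the superlattice corresponding to $y$, the invariant is $(dn,y)$.

Give the oriented unimodular bases $(w,\,w(x+i|w|^{-2}))$ the Haar measure $dw\,dx$. This induces a finite measure on the space $\mathcal X$ of unimodular lattices. Unfolding gives $\int_{\mathcal X}\sum_{w\text{ primitive}}\Omega(w)\,d\Lambda=\int_{\mathbb C}\Omega$. In particular, the set where $\operatorname{sv}(\Lambda)<\mu$ has measure $O(\mu^2)$. Similarly,
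$$\int_{\mathcal X}\ \sum_{\substack{(w,w')\text{ of}\\\text{invariant }(d,a)}}\Omega(w,w')\,d\Lambda=\int_{\mathbb C}\int_{\mathbb R}\Omega\big(w,\ d\cdot w(\theta-i|w|^{-2})\big)\,d\theta\,dw.\tag{5.4}$$
The right side does not depend on $a$.

### 5.3. A matrix attached to a lattice

For $\Lambda\in\mathcal X$ define a matrix $\mathbf M_G(\Lambda)$ as follows. Its rows are indexed by the superlattices $\Lambda'\supset\Lambda$ with index in $\mathcal C$. Its columns are indexed by the primitive $w\in\Lambda$ with $D\le|w|^2\le2D$. The entry is $G(x(\Lambda',w))$ if $w$ is primitive in $\Lambda'$, and $0$ otherwise.

**Lemma 5.** *We have $\|\mathbf M_G(\Lambda)\|_{\rm HS}^2\lessapprox R^4$ uniformly in $\Lambda$. Moreover, for an absolute $\delta_3>0$,*
$$\int_{\mathcal X}\|\mathbf M_G(\Lambda)\|_{\rm op}^2\,d\Lambda\lessapprox R^{4-\delta_3}.$$

*Proof.* Put $X=RD$ and $\alpha=\operatorname{sv}(\Lambda)$. The points $w^+/w=x(\Lambda,w)+i|w|^{-2}$ lie in the $\mathrm{SL}_2(\mathbb Z)$-orbit of a reduced point of imaginary part $\alpha^{-2}$. A hyperbolic ball of bounded radius contains $O(\alpha^{-2})$ points of this orbit. So an interval of length $1/D$ contains $O(\alpha^{-2})$ of the numbers $x(\Lambda,w)$.

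For a fixed index $c$, the numbers $x(\Lambda',w)$ are the numbers $(x(\Lambda,w)+j)/c$. An interval of length $1/X$ therefore contains $O(\alpha^{-2})$ of them.

Put $G^\sharp=|G|^2+X^{-2}|G'|^2$. By Sobolev's inequality, any set of rows has squared Hilbert–Schmidt norm
$$\ll\alpha^{-2}X\int_0^1G^\sharp(x)\,\#\{c:x\in\mathcal U_c\}\,dx.\tag{5.5}$$
Here $\mathcal U_c$ is the $1/X$-neighbourhood of the points $x(\Lambda',w)$ coming from the chosen rows of index $c$.

Let $z\in\Lambda'$ satisfy $0<|z|<|w|$, with $w$ primitive in $\Lambda'$. Then
$$z/w=\big(q\,x(\Lambda',w)-b\big)+iq/(c|w|^2)$$
for integers $b$ and $q=c[w,z]\ne0$. Up to sign, $(q,b)$ is counted by $\mathcal N_{\mu,X}(x)$ for all $x$ within $1/X$ of $x(\Lambda',w)$, with $\mu\ll|z|\sqrt R$.

Take $z$ to be a shortest vector of $\Lambda$. Then $c\mid q$, and each $q$ has $O(1)$ divisors in $\mathcal C$. Hence $\#\{c:x\in\mathcal U_c\}\ll\mathcal N_{O(\alpha\sqrt R),X}(x)$. By (5.5) and Lemma 2(i),
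$$\|\mathbf M_G(\Lambda)\|_{\rm HS}^2\lessapprox\alpha^{-2}X\cdot\alpha^2R\lessapprox R^4.$$

Now let $H\ge2$. Lattices with $\alpha<H^{-1/2}$ contribute $\lessapprox R^4/H$ to the integral in the lemma. Suppose that $\alpha\ge H^{-1/2}$. For the rows with $\operatorname{sv}(\Lambda')<1/(H\sqrt R)$, take $z$ shortest in $\Lambda'$. By (5.5) and Lemma 2(i), these rows have squared Hilbert–Schmidt norm $\lessapprox\alpha^{-2}XRH^{-2}\lessapprox R^4/H$.

Each remaining $\Lambda'$ has an oriented basis $z_1,z_2$ with $|z_i|\ll H/\sqrt R$. Identify $\Lambda$ with $\mathbb Z^2$ by a reduced oriented basis, and put $T=\sqrt R$. If $w=v_1z_1+v_2z_2$, then $v=gw$ for a matrix $g\in\mathcal M(O(H^{3/2}))$. Distinct $\Lambda'$ give distinct cosets $\mathrm{SL}_2(\mathbb Z)g$. Also $|v|$ is within a factor $(HK)^{O(1)}$ of $T^3$.

Apply a smooth partition of unity into four sectors in $v$, and in each sector rotate the basis by a power of $(z_1,z_2)\mapsto(z_2,-z_1)$. We may then assume that $v_2\ge|v|/2$. By (5.3),
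$$x(\Lambda',w)=\frac{\overline{v_1}}{v_2}-\frac{\operatorname{Re}(z_1/w)}{v_2}.$$
Remove the second term by (2.7), with $X_1=K^2P^{3/4}$. The resulting weight, including the sector cutoff, is a smooth function of the row variable $\sqrt R(z_1,z_2)$ and the column variable $w/\sqrt D$. It decays rapidly for $|\sigma|>(HK)^{O(1)}$. Separating the variables costs $(HK)^{O(1)}$ in operator norm.

We are left with submatrices of $(F(gw))$, where
$$F(v)=G(\overline{v_1}/v_2+\sigma/X_1)$$
on primitive $v$ with $|v|\le K'T^3$ and $v_2\ge T^3/K'$, and $F(v)=0$ otherwise. Here $K'=(HK(1+|\sigma|))^{O(1)}$.

The large sieve gives $\|F\|_2\ll K'^{O(1)}T^3$. Completing the sum over $v_1$ and using Lemma 2(ii) gives $\|\widehat F\|_\infty\ll K'^{O(1)}T^{3+12/5+\varepsilon}$. So Proposition 3 applies. The integral in the lemma is therefore
$$\lessapprox R^4\big(H^{-1}+H^{O(1)}R^{-\delta_1}\big).$$
Take $H$ to be a small power of $R$. ∎

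### 5.4. Proof of (5.2)

For a pair $w,w'$ write $d=[w',w]$ and $\theta=\operatorname{Re}(w'/w)/d$. Let $\Omega(w,w')=C_0\,\omega(|w|^2/D)\,\omega(D\theta)$, where the absolute constant $C_0$ makes (5.4) equal to 1. If $d\asymp D$, then $|w'|\asymp\sqrt D$ on the support of $\Omega$.

In $\Sigma$, split $y$ into classes $a\bmod d$ and insert (5.4). By (★), the sum over $y$ becomes a sum over superlattices $\Lambda_1+\Lambda_2$ in which $w$ and $w'$ are primitive, where $[\Lambda_i:\Lambda]=c_i$. By (5.3),
$$\frac y{dc_i}=x(\Lambda_i,w)+\frac\theta{c_i}.$$

Put $\Lambda_3=\Lambda+\mathbb Zw/s$ and $\Lambda^*=\Lambda_1+\Lambda_2+\Lambda_3$. Suppose that $w$ is primitive in $\Lambda_1$ and $\Lambda_2$. Then $w'$ is primitive in $\Lambda^*$ exactly when $(sy,q)=1$. In that case $(w/s,w')$ has invariant $(q,sy)$ in $\Lambda^*$, so
$$\frac{\overline{sy}}q=-x(\Lambda^*,w')+\frac{\operatorname{Re}(w/w')}{sq}.$$
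Thus primitivity in $\Lambda^*$ encodes both $(y,q)=1$ and $(d,s)=1$.

Detect $(d,P)=1$ by $\sum_{j\mid(d,P)}\mu(j)$, and fix $j\mid P$. The condition $j\mid d$ says that $w'\in\Lambda_4:=\mathbb Zw+j\Lambda$.

Remove the shifts $\theta/c_i$ by (2.7). We have $X_1\theta/c_i\lessapprox1$ and $hP/(sq)\lessapprox1$. Hence the remaining smooth factors form a function of $(w,w')/\sqrt D$ whose variables can be separated at cost $\lessapprox1$, uniformly in $c_1,c_2$. The bounds below are polynomial in the parameters $\sigma$ of (2.7), so the $\sigma$-integrals also cost $\lessapprox1$.

It therefore suffices to bound
$$\int_{\mathcal X}\sum_{\Lambda_1,\Lambda_2,\Lambda_3,\Lambda_4}|\mathcal B|\,|\mathcal P|\,d\Lambda,$$
where $c_1\ne c_2$ and
$$\mathcal B=\sum_w\rho(w)\,\mathbf M_1(\Lambda_1,w)\overline{\mathbf M_2(\Lambda_2,w)},\qquad\mathcal P=\sum_{\substack{w'\in\Lambda_4\\\text{primitive in }\Lambda^*}}\rho'(w')\,e\big(-hP\,x(\Lambda^*,w')\big).$$
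Here $\mathbf M_i$ is the matrix of §5.3 for a translate of $G_i$. The sum in $\mathcal B$ is over those $w$ that give rise to $\Lambda_3$ and $\Lambda_4$. The functions $\rho,\rho'$ on $\mathbb C$ are bounded by 1 and independent of the lattices, and $\rho'$ is supported on $|w'|\asymp\sqrt D$.

The pairs $(\Lambda_3,\Lambda_4)$ partition the columns. So $\sum|\mathcal B|^2\le\|\mathbf M_1\|_{\rm op}^2\|\mathbf M_2\|_{\rm HS}^2$, and Lemma 5 gives
$$\int_{\mathcal X}\sum|\mathcal B|^2\,d\Lambda\lessapprox R^{8-\delta_3}.\tag{5.6}$$

For $\mathcal P$, fix $c_1,c_2$ and put $n=c_1c_2s$. The lattice $\Lambda^*$ determines $\Lambda_1,\Lambda_2,\Lambda_3$. Extend the sum to all superlattices $\Lambda^*$ of index $n$, and open the square, with variables $w',w''$. The terms $w''=\pm w'$ contribute $O(nD)$.

In the other terms, put $d'=|[w'',w']|\ll D$. The sum over $\Lambda_4$ only imposes $j\mid d'$. By (★), (5.3) and (5.4), the terms with a given $d'$ and a given orientation equal $S(hP,hP;d'n)$ times an integral of size $O(D/d')$. Since $(hP,n)\lessapprox1$, Weil's bound gives
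$$\int_{\mathcal X}\sum|\mathcal P|^2\,d\Lambda\lessapprox\sum_{c_1,c_2}\Big(nD+D\sum_{d'\ll D}\frac{(hP,d')^{1/2}(d'n)^{1/2}}{d'}\Big)\lessapprox R^6.\tag{5.7}$$

Cauchy–Schwarz with (5.6) and (5.7) gives $\Sigma\lessapprox R^{7-\delta_3/2}$. This proves (5.2) and Theorem 4. ∎

## 6. Amplification and the circle method

By the approximate functional equation [IK, Theorem 5.3], it suffices to bound $S/\sqrt N$ for $N\le P^{3/2+\varepsilon}$, where
$$S=\sum_{r,n}A(r,n)\lambda(n)\chi(r)V(r^2n/N).$$
Here $V$ is supported in $[1,2]$ and $V^{(j)}\ll_j1$. By (2.1) and (2.4), the terms with a given $r$ contribute $\prec N\mathfrak a(r)/r^2$. In particular $S\prec N$.

### 6.1. The amplifier

Let $\delta_0>0$ be small. Consider the primes $\nu\nmid P$ in $[P^{2\delta_0},2P^{2\delta_0}]$. Since $\lambda(\nu)^2-\lambda(\nu^2)=\chi(\nu)$, either at least half of them have $|\lambda(\nu)|\ge1/2$, or at least half have $|\lambda(\nu^2)|\ge1/2$. Put $L=P^{\delta_0}$ in the first case and $L=P^{2\delta_0}$ in the second.

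In either case we obtain a set $\mathcal L\subset[L^2,4L^2]$ of $J\gg L/\log P$ pairwise coprime integers $\ell$ with $|\lambda(\ell)|\ge1/2$. Each $\ell$ equals $\nu$ or $\nu^2$ for a prime $\nu\ge L$. Put $b_\ell=1/\lambda(\ell)$.

We shall prove
$$S\prec N^{1/2}P^{3/4}L^{-1/6},\tag{6.1}$$
which implies Theorem 1. By the trivial bound we may assume $N\ge P^{3/2}/L$. Set
$$Y=NL^2,\quad Z=L^B,\quad Q=Z\sqrt Y,\quad D=P^{1/2}L^{2/3},\quad R=Q/D,\quad Y_r=Y/r^2.$$
The large absolute constant $B$ is fixed first, and then $\delta_0$ is taken small enough.

We have $\lambda(\ell n)=\lambda(\ell)\lambda(n)-1_{\nu\mid n}\,\chi(\nu)\lambda(\ell/\nu)\lambda(n/\nu)$. The second term contributes $\prec N\nu^{7/64-1/2}$, and the terms with $\nu\mid r$ contribute $\prec N/L$. Hence, up to an error $\prec NL^{-1/3}$,
$$S=\frac1J\sum_\ell b_\ell\sum_{(r,\ell)=1}\chi(r)\sum_nA(r,n)\lambda(\ell n)V(r^2n/N).$$

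For $\eta\in[\eta_0,\eta_0+1]$ and $r^2\le2N$ define
$$V_{\ell,\eta}(t)=\frac{V(t)\,(\ell t/L^2)^{1/2}}{W(\eta\ell t/L^2)},\qquad f_r=f(x+i\eta/Y_r),$$
$$E_r=\sum_{(\ell,r)=1}b_\ell\sum_nA(r,n)V_{\ell,\eta}(r^2n/N)e(-\ell nx).$$
By orthogonality, with the same error,
$$S=\frac{\sqrt Y}J\sum_r\frac{\chi(r)}r\int_{\eta_0}^{\eta_0+1}\!\!\int_0^1f_rE_r\,dx\,d\eta.\tag{6.2}$$
In $L^2(dx\,d\eta)$ we have $\|f_r\|\prec1$ and $\|E_r\|\prec\sqrt{JN}\,\mathfrak a(r)/r$.

### 6.2. Restricting to factorable moduli

Let $\mathcal C$ be the set of all primes in $[R,2R]$ not dividing $P$. Put
$$\vartheta(q)=\frac1{|\mathcal C|}\sum_{c\in\mathcal C,\ c\mid q}(c+1),\qquad\kappa^{-1}=\prod_{p\mid P}\Big(1-\frac1p\Big)\prod_{p\nmid P}\Big(1-\frac1{p^2}\Big)\int t\,\omega(t)\,dt.$$
Then $\kappa\prec1$, and $\vartheta(q)\prec1$ for $1\le q\le2Q$. Define
$$I_r(x)=\frac\kappa{Z^2}\sum_{(q,P)=1}\vartheta(rq)\,\omega\Big(\frac{rq}Q\Big)\sum_{\substack{a\in\mathbb Z\\(a,q)=1}}\omega\Big(Y_r\Big(x-\frac aq\Big)\Big).$$
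Let $I_r^0$ be the same function with $\vartheta$ replaced by 1. The spacing of Farey fractions gives $I_r,I_r^0\prec1$.

**Lemma 6.** *For $c\in\mathcal C$, let $g_c$ be a function on $\mathbb P^1(\mathbb F_c)$ with sum zero and $\ell^2$-norm $\|g_c\|$. For $1\le n\le P$,*
$$\sum_{(a,b)=1,\ |ab|\le n}\Big|\sum_cg_c(a:b)\Big|^2\prec\frac{R^2+n}R\sum_c\|g_c\|^2.$$

*Proof.* The $O(1)$ pairs with $ab=0$ contribute $\ll R\sum\|g_c\|^2$. If $ab\ne0$, then $O(1)$ primes $c$ divide $ab$, and each $c$ does so for $\prec n/R$ pairs. So the terms with $c\mid ab$ are acceptable.

On $\mathbb F_c^\times$, expand $g_c$ in Dirichlet characters. The coefficients have sum of squares $\ll\|g_c\|^2/R$, so the dual of (2.6) handles the nonprincipal characters. The principal coefficient is $O(\|g_c\|/R)$, because $g_c$ has sum zero. It contributes $\prec nR^{-1}\sum\|g_c\|^2$. ∎

**Lemma 7.** *For $r<L$,*
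$$\|E_r(I_r^0-1)\|\prec\sqrt N/L,\qquad\|f_r(I_r-I_r^0)\|\prec rL^{-2/3}.$$

*Proof of the first bound.* Consider the unimodular lattice
$$\Lambda_x=\{(q/\sqrt{Y_r},\ \sqrt{Y_r}(qx-a)):\ a,q\in\mathbb Z\},$$
and put $\Omega(t_1,t_2)=\omega(t_1)\omega(t_2/t_1)$. Then $I_r^0(x)$ is $\kappa Z^{-2}$ times the sum of $\Omega(u/Z)$ over primitive $u\in\Lambda_x$ with $(q,P)=1$.

For every lattice $\Lambda$,
$$\sum_{u\in\Lambda}\Omega(u/Z)=\frac{Z^2\int\Omega}{\operatorname{covol}\Lambda}+O\Big(\frac Z{\operatorname{sv}(\Lambda)}\Big).$$
Apply Möbius inversion over $j\mid(q,P)$, and over $g\mid(a,q)$ with $(g,P)=1$. Only $g\ll Z/\operatorname{sv}(\Lambda_x)$ occur. We obtain $I_r^0(x)-1\prec(Z\operatorname{sv}(\Lambda_x))^{-1}$.

Hence $I_r^0(x)-1\prec Z^{-1/2}$ unless $\mathcal N_{Z^{-1/2},Y_r}(x)\ge1$. Now $E_r/\sqrt N$ is a sum of at most $J$ functions of type $(Y_r,L^{O(1)})$. So Lemma 2(i) gives $\|E_r(I_r^0-1)\|\prec L^{O(1)}\sqrt{N/Z}$, with an exponent independent of $B$. Take $B$ large.

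*Proof of the second bound.* Since $r<R$, we have $\vartheta(rq)=\vartheta(q)$. Fold the strip of points $x+i\eta/Y_r$ onto $\Gamma_0(P)\backslash\mathbb H$. By (2.4),
$$\|f_r(I_r-I_r^0)\|^2\prec\frac P{Y_r}\sup_{z_0\in\mathbb H}\sum_{\substack{\gamma\in\Gamma_\infty\backslash\Gamma_0(P)\\\operatorname{Im}\gamma z_0\asymp1/Y_r}}\big|(I_r-I_r^0)(\operatorname{Re}\gamma z_0)\big|^2.\tag{6.3}$$

Fix $z_0$, and put $v_0=(\operatorname{Im}z_0)^{-1/2}$. Let $\Lambda=v_0(\mathbb Z+\mathbb Zz_0)$ and $\Lambda_P=v_0(\mathbb Z+P\mathbb Zz_0)$. To $\gamma$ with bottom row $(\gamma_1,\gamma_2)$ attach $v=v_0(\gamma_1z_0+\gamma_2)$. This vector is primitive in $\Lambda$, lies in $\Lambda_P$, and has $|v|^2\asymp Y_r$.

With $z=\gamma z_0$, reduced fractions $a/q$ correspond to primitive vectors $u=v(qz-a)\in\Lambda$. We have
$$q=[v,u],\qquad\operatorname{Re}z-a/q=\operatorname{Re}(u/v)/[v,u].$$
Every $v$ is a unit multiple of $v_0$ modulo $P\Lambda$. So the condition $(q,P)=1$ depends only on $u$.

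After inserting a cutoff for $|v|^2\asymp Y_r$, the weights in $I_r$ form a fixed smooth compactly supported function of $(v/\sqrt{Y_r},u/Z)$. Separating its variables reduces the sum in (6.3) to
$$\sum_v\Big|Z^{-2}\sum_u\alpha_u\big(\vartheta([v,u])-1\big)\Big|^2.\tag{6.4}$$
Here $|\alpha_u|\le1$, and $u$ runs over the $O(Z^2)$ primitive vectors of length $O(Z)$.

The expression inside the absolute value is $\sum_cg_c(v)$, where
$$g_c(v)=\frac1{|\mathcal C|Z^2}\sum_u\alpha_u\big((c+1)1_{c\mid[v,u]}-1\big).$$
This is a function with sum zero on $\mathbb P(\Lambda/c\Lambda)=\mathbb P(\Lambda_P/c\Lambda_P)$. Since $Z^2=o(R)$, two vectors $u$ define the same projective point only if they agree up to sign. Hence $\|g_c\|^2\prec Z^{-2}$.

In a reduced basis of $\Lambda_P$, the coordinates $(a,b)$ of $v$ are coprime and satisfy $|ab|\ll Y_r/P$. By Lemma 6, (6.4) is $\prec(R^2+Y_r/P)Z^{-2}$. Therefore (6.3) is
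$$\prec Z^{-2}+r^2P/D^2\ll r^2L^{-4/3}.\qquad∎$$

We now insert $I_r$ into the integral in (6.2). Use Lemma 7 for $r<L$, and $I_r\prec1$ for $r\ge L$. The error is
$$\prec\frac{\sqrt Y}J\sqrt{JN}\,L^{-2/3}\prec NL^{-1/6}.$$

On each arc write $x=a/q+\xi/Y_r$. Put $\zeta=\xi+i\eta$ and $V_\ell(t)=V_{\ell,\eta}(t)e(-\ell t\xi/L^2)$, so that $V_\ell^{(j)}\ll_j1$. Then $S$ is, up to an error $\prec NL^{-1/6}$, an average over $\zeta$ in a fixed compact subset of $\mathbb H$ of
$$\frac{\kappa\sqrt Y}{JQ^2}\sum_\ell b_\ell\sum_{(r,\ell)=1}r\chi(r)\sum_{(q,P)=1}\vartheta(rq)\,\omega\Big(\frac{rq}Q\Big)T_{r,\ell}(q),\tag{6.5}$$
where
$$T_{r,\ell}(q)=\sideset{}{^*}\sum_{a\bmod q}f\Big(\frac aq+\frac\zeta{Y_r}\Big)\sum_nA(r,n)V_\ell\Big(\frac{r^2n}N\Big)e\Big(-\frac{\ell na}q\Big).$$

### 6.3. Moduli not coprime to $\ell$

Let $q=\nu q_1$, and write $f(x+\zeta/Y_r)=\sum\alpha_me(mx)$. By (2.4) and the Hecke relation, $\sum|\alpha_m|^2\prec1$ and $\sum|\alpha_{\nu m}|^2\prec\nu^{-2/3}$. The sum over $a$ is the Ramanujan sum
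$$c_{\nu q_1}(m-\ell n)=\nu1_{\nu\mid m}\,c_{q_1}\Big(\frac{m-\ell n}\nu\Big)-1_{\nu\nmid q_1}\,c_{q_1}(m-\ell n).$$

Open both Ramanujan sums on the right. Apply Cauchy–Schwarz and the large sieve over $q_1\le2Q/(r\nu)$. Up to negligible tails, all frequencies are $\prec Y_r\le Q^2/(r\nu)^2$. This gives
$$\sum_{q\le2Q/r,\ \nu\mid q}|T_{r,\ell}(q)|\prec\nu^{-4/3}\,\frac{Q^2\sqrt N\,\mathfrak a(r)}{r^3}.$$
These terms contribute $\prec NL^{-1/3}$ to (6.5).

Renaming $rq$ as $q$, we conclude that
$$S\prec NL^{-1/6}+\frac1J\sup_\zeta\Big|\sum_\ell b_\ell\mathcal T_\ell\Big|,\tag{6.6}$$
where
$$\mathcal T_\ell=\frac{\sqrt Y}{Q^2}\sum_{(q,\ell P)=1}\vartheta(q)\,\omega(q/Q)\sum_{r\mid q}r\chi(r)\,T_{r,\ell}(q/r).$$

## 7. Dualisation and the end of the proof

Put $M=PZ^2$ and $X=Q^3/N$. Apply (2.3) and (2.5) to $T_{r,\ell}(q/r)$. As $r$ runs over the divisors of $q$ and $a$ over the units modulo $q/r$, the residue $u=r\bar a$ runs once over $\mathbb Z/q\mathbb Z$. Also $\chi(r)\chi(q/r)=\chi(q)$. So, apart from the factor $(\zeta/|\zeta|)^{-k}$,
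$$\mathcal T_\ell=\frac{\sqrt Y}{Q^2}\sum_{(q,\ell P)=1}\vartheta(q)\,\omega(q/Q)\,q\chi(q)\sum_{u\bmod q}\tilde f_q(u)\,\tilde E_q(u),\tag{7.1}$$
where
$$\tilde f_q(u)=\tilde f\Big(-\frac{\overline Pu}q-\frac Y{Pq^2\zeta}\Big),\qquad\tilde E_q(u)=\sum_\pm\sum_{g\mid q}\sum_n\frac{A(n,g)}{gn}S\Big(-\bar\ell u,\pm n;\frac qg\Big)\Phi_{V_\ell}^\pm\Big(\frac{g^2nN}{q^3}\Big).$$

Insert a dyadic partition of unity $\sum_{X'}\rho(n/X')=1$ with $\rho\ge0$. Blocks $(g,X')$ with $g^2X'>LX$ are negligible, by moving the contour far to the right. We discard them.

### 7.1. Blocks with $X'\le X/L^{20}$

Reversing (2.5) and applying the large sieve for each $r$ gives
$$\sum_q\sum_u|\tilde f_q(u)|^2\prec\sum_rQ^2/r^2\ll Q^2.$$

In the part of $\tilde E_q$ coming from these blocks, write $\Phi^\pm$ as an integral on $\operatorname{Re}s=-3/5$. Apply Cauchy–Schwarz over $g\mid q$, Parseval in $u$, and then the large sieve with moduli $q/g$. The sums over $n$ have length $\ll LX/g^2\le(Q/g)^2$. The sum over $q$ and $u$ of the squared absolute value of this part is therefore
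$$\prec\sum_g\frac{Q^3}{g^2}\sum_{n\ll X/L^{20}}\frac{|A(n,g)|^2}{g^2n^2}\Big(\frac{g^2n}X\Big)^{6/5}\ll\frac{Q^3}{XL^4}\sum_g\frac{\mathfrak a(g)^2}{g^{8/5}}\ll\frac N{L^4}.$$
By Cauchy–Schwarz, these blocks contribute $\prec\sqrt{YN}\,L^{-2}=N/L$ to each $\mathcal T_\ell$.

### 7.2. The remaining blocks

Now $X/L^{20}<X'\le LX$ and $g\le L^{11}$. Expand
$$\tilde f_q(u)=\sum_{m\ne0}\frac{\overline{\lambda(|m|)}}{\sqrt{|m|}}\,W_\zeta\Big(\frac{mQ^2}{Mq^2}\Big)e\Big(-\frac{m\overline Pu}q\Big).$$
Here $y^jW_\zeta^{(j)}(y)\ll_j|y|^{1/3}e^{-c_0|y|}$ for some constant $c_0>0$. We may truncate to $|m|\le P^\varepsilon M$.

The sum over $u$ in (7.1) vanishes unless $(m,q)=g$. In that case, with $m=gm'$, it equals
$$q\,e\Big(\mp\frac{nP\,\overline{\ell m'}}{q/g}\Big).$$

Open $\vartheta(q)$ and write $q=gcd$, with $c\in\mathcal C$ and $D/(2g)\le d\le2D/g$. Separate the variables by Mellin inversion, on $\operatorname{Re}s=0$ for $\omega$ and $W_\zeta$, and on $s=-1/2+i\tau$ for $\Phi^\pm$. All three transforms decay rapidly, uniformly in our parameters. The factor $\widetilde V_\ell(-s)$ and the condition $(\ell,g)=1$ are absorbed into $b_\ell$.

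Up to a factor $P^\varepsilon$, the contribution of one block to $\sum_\ell b_\ell\mathcal T_\ell$ is thus bounded by an integral, against a rapidly decaying weight, of expressions
$$\sqrt{\frac YX}\sum_{\substack{D/(2g)\le d\le2D/g\\(d,P)=1}}\ \sum_{0<|m'|\le P^\varepsilon M/g}\frac{|\lambda(g|m'|)|}{\sqrt{g|m'|}}\ \Big|\sum_{\substack{c,\ \ell\\(\ell m',cd)=1}}\beta_cb_\ell'\,G\Big(\frac{P\,\overline{\ell m'}}{cd}\Big)\Big|.$$
Here $|\beta_c|,|b_\ell'|\le1$, and
$$G(x)=\sum_nA(n,g)\,n^{-1/2-i\tau}\rho(n/X')\,e(\mp nx),\qquad\|G\|_2\ll\mathfrak a(g).$$

The hypotheses of Theorem 4 hold with $K=(L(1+|\tau|))^{O(1)}$. By Cauchy–Schwarz, (2.4) and Theorem 4, the block contributes
$$\prec\sqrt{\frac YX}\,\Big(\frac Dg\Big)^{1/2}\Big(\frac{DMRJ\,\mathfrak a(g)^2}{g^2}+L^{O(1)}P^{7/4-\delta_2}\Big)^{1/2}.$$
We have $DMR/g^2\ge P^{7/4}L^{-O(1)}$. So the first term dominates if $\delta_0$ is a sufficiently small absolute constant.

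The series $\sum_g\mathfrak a(g)g^{-3/2}$ converges. Summing over $g$ and $X'$ therefore gives
$$\prec\Big(\frac YX\,D^2MRJ\Big)^{1/2}=(NDPJ)^{1/2}.$$

Insert this bound and that of §7.1 into (6.6). Since $D=P^{1/2}L^{2/3}$ and $J\gg L/\log P$,
$$S\prec NL^{-1/6}+(NDP/J)^{1/2}\prec N^{1/2}P^{3/4}L^{-1/6}.$$
This is (6.1). As $L\ge P^{\delta_0}$, Theorem 1 follows for any $\delta<\delta_0/6$. ∎
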